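\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xan}{\mathcal{X}_{an}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
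\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{Galois groups of hyperbolic Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that only finitely many hyperbolic $3$-manifolds of bounded volume have a trace field that is solvable by radicals. In fact, apart from finitely many exceptions, the Galois group involves a large alternating group. The same method proves Lehmer's conjecture for all algebraic numbers whose Galois group has no large alternating composition factor, and so for all numbers expressible by radicals.

As an application, we find all rational linear relations among the Bloch invariants of the long Dehn fillings of a one-cusped manifold. They all come from linear automorphisms of its holonomy variety.
\end{abstract}

\maketitle
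\tableofcontents

\section{Introduction}

\subsection{Main result I}
All hyperbolic $3$-manifolds in this paper are complete, orientable and of finite volume. The invariant trace field $k(N)$ of such a manifold $N$ is a number field. We write $\Gal(N)$ for the Galois group of its normal closure over $\Q$. Our starting point is a theorem of Jeon.

\begin{theorem}[\cite{J0}]\label{jeon}
For all $V$ and $D$, only finitely many hyperbolic $3$-manifolds have volume at most $V$ and trace field of degree at most $D$.
\end{theorem}

For the fillings of a one-cusped manifold this goes back to Hodgson (see also \cite{LR}). In that case Garoufalidis and Jeon \cite{GJ} showed, assuming Lehmer's conjecture, that the degree grows linearly with the slope.

These results concern the degree alone. Here we ask what the Galois group is and, first of all, how often Thurston's gluing equations can be solved by radicals. A large degree does not rule this out. The cyclic branched covers of the figure-eight knot have solvable trace fields of unbounded degree, and they cover orbifolds of bounded volume \cite[\S4.8]{MR}. We know of no earlier general result on the question.

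Recall that a \emph{section} of a group is a quotient of a subgroup. Let $\Alt_m$ and $\Sym_m$ be the alternating and symmetric groups, and let $\sys N$ be the length of a shortest closed geodesic in $N$.

\begin{theorem}\label{main}
For every $V$ there is $c>0$ such that, for all but finitely many hyperbolic $3$-manifolds $N$ of volume at most $V$, the group $\Gal(N)$ has a section $\Alt_m$ with
\[
m\geq (\sys N)^{-c}.
\]
In particular, $\Gal(N)$ is solvable for only finitely many $N$ of volume at most $V$.
\end{theorem}

The last assertion follows because only finitely many such $N$ have systole above a given positive bound. The theorem contains Theorem \ref{jeon}. By the examples above, it fails for orbifolds, and it fails without the volume bound.

With one cusp, the alternating group accounts for the whole field up to logarithmic factors. For a slope $s=(p,q)$, let $|s|$ be its Euclidean norm and $\M_s$ the corresponding filling of $\M$.

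\begin{theorem}\label{onecusp}
There is an absolute constant $\kappa_0$ with the following property. Let $\M$ be a one-cusped hyperbolic $3$-manifold and let $|s|$ be sufficiently large. Put $\ell=(\log|s|)^{\kappa_0}$. Then there are fields $K\subset K'\subset k(\M_s)$ such that
\[
[K:\Q]\leq \ell,\qquad [k(\M_s):K']\leq \ell,\qquad m:=[K':K]\geq |s|/\ell,
\]
and the normal closure of $K'/K$ has Galois group $\Alt_m$ or $\Sym_m$.
\end{theorem}

\subsection{An arithmetic form of Theorem \ref{onecusp}}
Theorem \ref{onecusp} comes from a statement about arbitrary algebraic numbers. Let $\alpha\in\Qb^*$ not be a root of unity, and let $\mu(\alpha)$ be the logarithm of its Mahler measure. Let $d(\alpha)$ be the number of its conjugates, where multiplicatively dependent conjugates are identified. Some positive power of $\alpha$ has degree $d(\alpha)$ or $2d(\alpha)$.

\begin{theorem}\label{arith}
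There is an absolute constant $\kappa$ with the following property. Put $d=d(\alpha)$ and $\Lambda=\big((2+\mu(\alpha))\log 3d\big)^{\kappa}$, and suppose $d\geq\Lambda^{10}$. Then there are fields $K\subset K'\subset\Q(\alpha+\alpha^{-1})$ with $[K:\Q]\leq\Lambda$ and $[K':\Q]=d$, such that the normal closure of $K'/K$ has Galois group $\Alt_m$ or $\Sym_m$, where $m=[K':K]\geq 7$. Moreover, $\Alt_m$ is a composition factor of the Galois group of $\alpha$ over $\Q$.
\end{theorem}

Lehmer's conjecture asserts that $\mu(\alpha)$ is bounded below by a positive absolute constant. We obtain it, with room to spare, outside the alternating case.

\begin{corollary}\label{lehmer}
There is an absolute constant $c>0$ such that $\mu(\alpha)\geq c\,d(\alpha)^{c}$ whenever the Galois group of $\alpha$ has no composition factor $\Alt_m$ with $m\geq\max\{7,d(\alpha)^{9/10}\}$. In particular, Lehmer's conjecture holds for all algebraic numbers expressible by radicals.
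\end{corollary}

The closest earlier result is due to Amoroso and David \cite{AD}. They proved Lehmer's conjecture when the order of the Galois group is bounded by a fixed power of the degree; see also \cite{AM,AZ}. A solvable permutation group can have order exponential in its degree, and to our knowledge the solvable case was open.

Theorem \ref{arith} applies to every factor of every integer polynomial with small coefficients. For example, if the absolute values of the coefficients sum to at most $B\geq 2$, then each root expressible by radicals has a positive power of degree $O((\log B)^{1/c})$, whatever the degree of the polynomial. Large Galois groups were known for special families such as trinomials \cite{CMS}, and for random polynomials \cite{BK}.

\subsection{Main result II}
Thurston \cite{Th2} asked about rational relations among hyperbolic volumes. The known relations are explained by relations among Bloch invariants $\beta(N)\in\mathcal{B}(\Qb)\otimes\Q$ \cite{NY}. We determine the latter for the long fillings of a one-cusped manifold $\M$.

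Let $\Xan\subset\C^2$ be the analytic holonomy variety of $\M$ (Section \ref{hol}). Let $\Aut^{\pm}\X$ be the group of $\sigma\in\GL_2(\Q)$ which carry the germ of $\Xan$ at $0$ to itself or to its complex conjugate. This group has at most $12$ elements, and $\det\sigma$ is $1$ in the first case and $-1$ in the second (Lemma \ref{aut}). Two slopes, viewed as primitive row vectors, are \emph{related by $\sigma$} if $s'\sigma=\pm s$.

\begin{theorem}\label{bloch}
For every one-cusped hyperbolic $3$-manifold $\M$ there is $R_0$ such that the following hold for slopes of norm greater than $R_0$.
\begin{enumerate}
\item Suppose $s$ and $s'$ are related by $\sigma\in\Aut^{\pm}\X$. If $\det\sigma=1$, then $\beta(\M_s)=\beta(\M_{s'})$. If $\det\sigma=-1$, then $\beta(\M_s)+\overline{\beta(\M_{s'})}=\beta(\M)+\overline{\beta(\M)}$.
\item As $s$ runs over any set of pairwise unrelated slopes, the elements $\beta(\M_s)$ and $\overline{\beta(\M_s)}$ are linearly independent over $\Q$, modulo the span of $\beta(\M)$ and $\overline{\beta(\M)}$.
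\end{enumerate}
\end{theorem}

The main point is (2), in which $R_0$ does not depend on the number of terms in a relation. Part (1) follows Champanerkar \cite{Ch} and Jeon and Oh \cite{JO}, who treat rational holonomy curves.

The rational scissors congruence class of $N$ corresponds to $\beta(N)-\overline{\beta(N)}$ \cite{DS,NY}. So related long fillings have the same class, and unrelated ones have linearly independent classes. Ramakrishnan's conjecture on the injectivity of the regulator would turn this into the same statement for volumes. We prove nothing unconditional about the volumes themselves.

\subsection{Remarks on the approach}
The proof of Theorem \ref{bloch} uses an idea of Jeon \cite{J1,J2}. He regards two fillings as one point of $\X\times\X$, and shows that a multiplicative coincidence between their core holonomies comes from a linear automorphism of the holonomy variety. Such an automorphism is a rational matrix of finite order, and the lowest terms of the potential function control it.

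For Theorem \ref{main}, we compare a filling with its own Galois conjugates. A Galois automorphism that preserves the span of the core holonomies acts on it by a rational matrix of finite order. If too many of them act trivially, a subvariety of the holonomy variety acquires a continuous group of translations, which the cusp shapes forbid (Lemma \ref{kummer}). So there are many different conjugate spans. Since the heights are small, a lower bound of Lehmer type forces independent spans to have nearly independent fields of definition. We then show that only alternating and symmetric groups can permute rational subspaces in this way. In Section \ref{relations} we use Jeon's idea to compare different fillings.

Applying higher-dimensional Lehmer bounds to conjugates, together with bounds for finite subgroups of $\GL_n(\Q)$, is an idea of Amoroso and David \cite{AD}. Playing such bounds against B\'ezout's theorem is the method of Bombieri, Masser and Zannier. Section \ref{groups} uses the classification of finite simple groups.

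We do not decide between $\Alt_m$ and $\Sym_m$, and we do not identify the two small extensions in Theorem \ref{onecusp}. Nor do we prove Lehmer's conjecture in the alternating case.

\subsection{Outline of the paper}
Section \ref{prelim} lists the results we quote. Section \ref{groups} contains the group theory, and Section \ref{lehmersec} deduces Theorem \ref{arith} from it. Theorems \ref{main} and \ref{onecusp} are proved in Section \ref{fillings}, and Theorem \ref{bloch} in Section \ref{relations}.

\section{Preliminaries}\label{prelim}

\subsection{The holonomy variety}\label{hol}
We refer to \cite{Th,NZ,PP,J2} for this subsection. Let $\M$ have $n$ cusps. Let $u_j,v_j$ be the logarithmic holonomies of the $j$th meridian and longitude, and put $M_j=e^{u_j}$, $L_j=e^{v_j}$. The small deformations of the complete structure form an $n$-dimensional complex manifold $\Xan\subset\C^{2n}$, given by
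\[
v_j=u_j\,\tau_j(u_1,\dots,u_n)\qquad(1\leq j\leq n).
\]
Here $\tau_j$ is even in each variable, and the cusp shape $\tau_j(0)$ is not real. At the origin $a\,du_j+b\,dv_j=(a+b\tau_j(0))\,du_j$. By compactness we may therefore shrink $\Xan$ so that the following holds.
\begin{itemize}
\item[(T)] For all nonzero real pairs $(a_j,b_j)$, the $n$ forms $a_j\,du_j+b_j\,dv_j$ are a basis of every cotangent space of $\Xan$.
\end{itemize}

Let $\X\subset\Gm^{2n}$ be the Zariski closure over $\Q$ of $\exp\Xan$. It has pure dimension $n$. Embed its normalization $\widetilde{\X}$ in some $\Gm^{2n}\times\mathbb{A}^{a}$ over $\Q$. Being a smooth branch of $\X$, the manifold $\Xan$ is identified with an open subset of $\widetilde{\X}(\C)$. Degrees and heights on $\widetilde{\X}$ are taken in $\mathbb{P}^{2n+a}$.

A filling $N$ along long slopes $s_j=(p_j,q_j)$ corresponds to a point $z\in\Xan$ with $p_ju_j+q_jv_j=2\pi\sqrt{-1}$. At this point
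\begin{equation}\label{core}
(M_j,L_j)=(t_j^{-q_j},t_j^{p_j}),
\end{equation}
where $t_j^{\pm1}$ is the exponential of the complex length of the $j$th core geodesic. Thus $|t_j|\neq1$ and $t_j+t_j^{-1}\in k(N)$. The length of the core is comparable to $|s_j|^{-2}$. For an unfilled cusp we have $u_j=v_j=0$, and we set $s_j=(1,0)$ and $t_j=1$. By (T), $z$ is an isolated solution in $\widetilde{\X}$ of the \emph{filling equations} $M_j^{p_j}L_j^{q_j}=1$. In particular it is algebraic.

By the theorem of J{\o}rgensen and Thurston, every sequence of pairwise non-isometric manifolds of bounded volume has a subsequence obtained from a single $\M$, by filling a fixed nonempty set of cusps along slopes that tend to infinity.

\subsection{Heights}
Let $\V$ be the group $\Qb^*$ modulo roots of unity. It is a $\Q$-vector space, which we write additively, and $\Gal(\Qb/\Q)$ acts on it linearly. The absolute logarithmic Weil height $h$ is Galois invariant, and it extends to a norm on $E\otimes\mathbb{R}$ for each finite-dimensional subspace $E\subset\V$. We have $\mu(\alpha)=[\Q(\alpha):\Q]\,h(\alpha)$.

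The following is Delsinne's relative version of the theorem of Amoroso and David.

\begin{theorem}[\cite{De}]\label{delsinne}
For each $r\geq1$ there are $c_r,\kappa_r>0$ such that, if $\alpha_1,\dots,\alpha_r\in\Qb^*$ are multiplicatively independent and $[\Qab(\alpha_1,\dots,\alpha_r):\Qab]\leq D$, then
\[
h(\alpha_1)\cdots h(\alpha_r)\geq \frac{c_r}{D(\log 3D)^{\kappa_r}}.
\]
\end{theorem}

For a finitely generated subgroup $A\subset\V$, let $F_A$ be the field generated over $\Qab$ by representatives of its elements, and put $\deg A=[F_A:\Qab]$. Let $\covol A$ be the covolume of $A$ in $A\otimes\mathbb{R}$, for the measure that gives the unit ball of $h$ volume $1$. Put $\covol 0=1$.

\begin{lemma}\label{lattice}
The following hold, with positive constants depending only on the ranks.
\begin{enumerate}
\item $\deg A\cdot\covol A\geq c\,(\log(3\deg A))^{-C}$.
\item $\deg(A+A')\deg(A\cap A')\leq\deg A\deg A'$.
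\item $\covol(A+A')\covol(A\cap A')\leq C\covol A\covol A'$.
\item If $A$ has finite index in $A'$, then $\deg A'\cdot\covol A'\leq\deg A\cdot\covol A$.
\item If $U\subset A$ and $a_1,\dots,a_r\in A$ form a basis of $\Q A/\Q U$, then $\covol A\leq C\,h(a_1)\cdots h(a_r)\covol U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem \ref{delsinne} and Minkowski's second theorem. For (2), note that $F_{A+A'}=F_AF_{A'}$ and that both factors contain $F_{A\cap A'}$. For (4), the field $F_{A'}$ is obtained from $F_A$ by extracting roots, so $[F_{A'}:F_A]\leq[A':A]$.

For (3) and (5), John's theorem allows us to replace $h$ by a Euclidean norm. Then (5) is Hadamard's inequality. Part (3) is the standard inequality expressing that the isomorphism $A/(A\cap A')\to(A+A')/A'$ does not increase quotient norms.
\end{proof}

We also need two results on subvarieties of tori.

\begin{lemma}\label{ess}
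Let $\mathcal{C}\subset\Gm^2$ be a curve, no component of which is a translate of a subtorus. Then the number of points of $\mathcal{C}$ in a subgroup of $(\C^*)^2$ of rank at most $2$ is bounded in terms of $\mathcal{C}$.
\end{lemma}

\begin{proof}
At such a point, split the equation of $\mathcal{C}$ into minimal vanishing subsums. By \cite[Theorem 1.1]{ESS}, a linear equation has boundedly many nondegenerate solutions in a group of bounded rank. So the ratios of the monomials within each subsum take boundedly many values. The exponents of these ratios span $\Q^2$, since otherwise $\mathcal{C}$ would contain a translate of a one-dimensional subtorus. Hence the ratios determine the point up to bounded ambiguity.
\end{proof}

The second is the case of surfaces in $\Gm^4$ of the torsion finiteness theorem in codimension two.

\begin{theorem}[{\cite[Theorem 1.7]{BMZ}}]\label{bmz}
Let $\mathcal{S}\subset\Gm^4$ be an irreducible surface over $\Qb$ that lies in no proper algebraic subgroup. The points of $\mathcal{S}$ that lie in algebraic subgroups of dimension at most $1$ are contained in finitely many algebraic subgroups of dimension at most $2$.
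\end{theorem}

\subsection{Finite groups}
If $G$ acts on a set and $S$ is a subset, $G_S$ and $G_{(S)}$ denote its setwise and pointwise stabilizers. If $S$ is invariant, $G^S$ denotes the induced permutation group. We use the following facts.

\begin{itemize}
\item[(G1)] (Minkowski \cite{Mi}.) A finite subgroup of $\GL_e(\Q)$ has order bounded in terms of $e$. Each prime divides this order with exponent at most $2e$.
\item[(G2)] (Jordan.) A finite subgroup of $\GL_e(\C)$ has an abelian normal subgroup of index bounded in terms of $e$.
\item[(G3)] (Babai, Cameron and P\'alfy \cite{BCP}.) For each $m_0$ there is an integer $c$ with the following property. A primitive group of degree $b$ and order greater than $b^c$ has a composition factor that is alternating of degree greater than $m_0$, or classical of dimension greater than $m_0$.
\item[(G4)] (O'Nan--Scott \cite[Chapter 4]{DM}.) A primitive group is affine, almost simple, of diagonal type, or contained in a wreath product $\Sym_m\wr\Sym_l$ in product action with $l\geq2$.
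\item[(G5)] (\cite[\S5.2]{DM}.) For large $m$, every faithful primitive action of $\Alt_m$ or $\Sym_m$ of degree less than $\binom m5$ is the action on $a$-element subsets for some $1\leq a\leq4$.
\item[(G6)] (\cite[Tables 5.1.A and 5.2.A]{KL}.) Let $\Sigma$ be a classical simple group with natural module $\mathbb{F}_Q^{\nu}$, where $\nu$ is large. Then $|\mathrm{Out}\,\Sigma|\leq Q^{\nu}$, and every proper subgroup of $\Sigma$ has index at least $Q^{\nu/2}$.
\end{itemize}

\subsection{The Bloch invariant}\label{blochsec}
Suppose $\M$ has one cusp. Thurston's gluing equations define an irreducible curve $\mathcal{D}$ over $\Qb$ with a branch parametrized by $\Xan$ \cite{NZ,PP}. The shapes $z_l\neq0,1$ and the holonomies $M,L$ are functions on $\mathcal{D}$. By the symplectic property of the gluing equations \cite{NZ,Ch}, there is a rational constant $c_0$ with
\begin{equation}\label{wedge}
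\sum_l z_l\wedge(1-z_l)=c_0\,M\wedge L\quad\text{in }\Big(\bigwedge\nolimits^2\Qb(\mathcal{D})^*\Big)\otimes\Q.
\end{equation}
The value of $\sum_l[z_l]$ is $\beta(\M)$ at the complete structure, and $\beta(\M_s)$ at the point of a long filling \cite{NY}. The shapes at the latter point generate a field containing $k(\M_s)$. B\'ezout's theorem therefore gives
\begin{equation}\label{upper}
[k(\M_s):\Q]\leq C|s|.
\end{equation}

\begin{lemma}\label{stab}
If $N$ is closed, the stabilizer of $\beta(N)$ in $\Gal(\Qb/\Q)$ is $\Gal(\Qb/k(N))$.
\end{lemma}

\begin{proof}
By \cite{NY}, $\beta(N)$ comes from $\mathcal{B}(k(N))\otimes\Q$, and the Bloch--Wigner function of $g\beta(N)$ is the volume of the conjugate $g\rho$ of the holonomy representation $\rho$. If $g$ fixes $\beta(N)$, then $g\rho$ has the same volume as $\rho$. By volume rigidity \cite[Theorem 6.1]{Du} and Mostow rigidity, $g\rho$ is then conjugate to $\rho$ in $\mathrm{PSL}_2(\C)$. So $g$ fixes $k(N)$.
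\end{proof}

\section{Strategy for classifying the Galois group}\label{groups}

In this section we consider a group permuting rational subspaces, in such a way that independent subspaces move almost independently. For a set $S$ of subspaces, $\langle S\rangle$ denotes their sum.

\subsection{The primitive case}

\begin{proposition}\label{primitive}
For each $r\geq1$ there are $k=k(r)\geq2$ and $b_0=b_0(r)\geq7$ with the following property. Let $G$ be a finite group of automorphisms of a $\Q$-vector space. Let $B$ be a set of $b\geq b_0$ subspaces of dimension $r$, any two meeting in $0$, which $G$ permutes primitively. Suppose
\begin{equation}\label{hyp}
[G:G_{(S)}]\geq b^{\frac{\dim\langle S\rangle}{r}-\frac14}\qquad\text{for all }S\subset B\text{ with }|S|\leq k.
\end{equation}
Then $G^B$ is $\Alt_b$ or $\Sym_b$.
\end{proposition}

\begin{proof}
We may assume that the vector space is $E=\langle B\rangle$. Write $\overline G=G^B$. We begin with two consequences of \eqref{hyp}. Applying it to pairs gives:
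\begin{equation}\label{subdeg}
\text{every orbit of $G_x$ on $B\setminus\{x\}$ has at least $b^{3/4}$ elements.}
\end{equation}
Next, for a subset $S\subset B$ of any size and an integer $j$ with $r(j+1)\leq k$,
\begin{equation}\label{span}
[G:G_{(S)}]\leq b^j\quad\Longrightarrow\quad\dim\langle S\rangle<r(j+1).
\end{equation}
Otherwise at most $r(j+1)$ members of $S$ would span a space of dimension at least $r(j+1)$, and their pointwise stabilizer would have index at least $b^{j+3/4}$. We shall use \eqref{span} for three values of $j$, each depending only on $r$. We choose $k$ to allow them, and then take $b_0$ large.

Fix $m_0$, large in terms of $r$, and let $c\geq4$ be as in (G3). If $|\overline G|\leq b^c$, then $\dim E<r(c+1)$ by \eqref{span}, and (G1) bounds $b$. So
\begin{equation}\label{big}
|\overline G|>b^c,
\end{equation}
and $\overline G$ has a composition factor $\Sigma$ that is alternating of degree greater than $m_0$ or classical of dimension greater than $m_0$. We go through the cases of (G4).

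\begin{enumerate}
\item \emph{Product action.} Here $b=m^l$ with $l\geq2$. The points that differ from $x$ in exactly one coordinate form a $G_x$-invariant set of size $l(m-1)\leq\sqrt b\log_2b$. This contradicts \eqref{subdeg}.

\item \emph{Diagonal type.} Here $B$ is the set of cosets of the diagonal in $T^l$, where $T$ is simple and $l\geq2$. The stabilizer of the trivial coset lies in $\Aut T\times\Sym_l$. If $l=2$, then $b=|T|$. Since $T$ has two generators, $|\overline G|\leq2b^3$, contrary to \eqref{big}. If $l\geq3$, the cosets of elements with exactly one nontrivial coordinate form an invariant set of size at most $l|T|\leq\sqrt b\,(1+\log_2b)$. This contradicts \eqref{subdeg}.

\item \emph{Affine type.} Identify $B$ with a vector space over a prime field. Choose $j$ with $2^j\geq r(j+2)$. We look for an affine cube in $B$ whose vertices span too much.

The simple group $\Sigma$ is a section of the image of $G$ in some irreducible constituent $E_1$ of $E\otimes\C$. As $m_0$ is large, (G2) gives $\dim E_1>4^j$. Equip $E_1$ with an invariant Hermitian product. Choose $x_0\in B$ and a unit vector $v$ in the image of $x_0\otimes\C$ under an equivariant projection onto $E_1$.

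Choose $y_0,\dots,y_j\in B$ uniformly and independently. For $I\subset\{1,\dots,j\}$, put $x_I=y_0+\sum_{i\in I}y_i$. These $2^j$ points are uniformly distributed and pairwise independent. Given them, choose independently for each $I$ a uniform element $g_I$ of $\{g\in G:gx_0=x_I\}$. The $g_I$ are then uniform in $G$ and pairwise independent. By Schur orthogonality, the expected value of
\[
\sum_{I\neq I'}|(g_Iv,g_{I'}v)|^2
\]
is at most $4^j/\dim E_1<1$. For some outcome the sum is less than $1$, and then the Gram matrix of the vectors $g_Iv$ is invertible. For that outcome $S=\{x_I\}$ satisfies $\dim\langle S\rangle\geq2^j$.

But an affine map that fixes $y_0$ and all $y_0+y_i$ fixes $S$ pointwise. So $[G:G_{(S)}]\leq b^{j+1}$, and \eqref{span} gives $\dim\langle S\rangle<r(j+2)$, a contradiction.

\item \emph{Almost simple type, with $\Sigma$ classical.} Outer automorphism groups of finite simple groups are solvable, so $\Sigma$ is the socle. Let $\mathbb{F}_Q^\nu$ be its natural module and $p$ the characteristic. By (G6), $Q^\nu\leq b^2$ and $[\overline G:\Sigma]\leq b^2$.

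Put $e=82r$. Since $\nu>m_0$, the group $\Sigma$ contains a copy $A$ of $\SL_e(\mathbb{F}_p)$. In the linear case it acts as $g\oplus1$. In the other cases it acts as $g\oplus(g^{T})^{-1}\oplus1$, on two dual totally singular subspaces and their orthogonal complement. The group $A$ is generated by fewer than $2e$ elementary matrices, each acting by an operator $a$ with $\rk(a-1)\leq2$. There are at most $Q^{4\nu}$ such operators. Hence the centralizer of $A$ has index at most $Q^{8e\nu}\leq b^{16e}$ in $\Sigma$.

Let $S=Ax$ be a nontrivial orbit. An element that centralizes $A$ and fixes $x$ fixes $S$ pointwise. So $[G:G_{(S)}]\leq b^{16e+3}$, and $\dim\langle S\rangle\leq20re$ by \eqref{span}. The image of $G_S$ in $\GL(\langle S\rangle)$ has $\mathrm{PSL}_e(\mathbb{F}_p)$ as a section, so its order is divisible by $p^{e(e-1)/2}$. Now (G1) gives $e(e-1)/2\leq40re$, which is false.

\item \emph{Almost simple type, with $\Sigma=\Alt_m$.} The images of $x$ under the $3$-cycles form a $G_x$-invariant set, and it is not $\{x\}$ because the socle is transitive. So $b^{3/4}\leq m^3$ by \eqref{subdeg}, and $b\leq m^4<\binom m5$. By (G5), $B$ is the set of $a$-element subsets with $1\leq a\leq4$. If $a\geq2$, then $G_x$ has an orbit of size $a(m-a)\leq4m<b^{3/4}$. Hence $a=1$ and $b=m$.
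\end{enumerate}
Only the last case occurs, and it gives the conclusion.
\end{proof}

\subsection{The transitive case}

\begin{corollary}\label{transitive}
Let $G$ be a finite group of automorphisms of a $\Q$-vector space. Let $\Omega$ be an orbit of $d\geq b_0(r)^2$ subspaces of dimension $r$, any two meeting in $0$. Suppose that $1\leq\Lambda\leq d^{1/10}$ and
\begin{equation}\label{hyp2}
[G:G_{(S)}]\geq \Lambda^{-1}d^{\frac{\dim\langle S\rangle}{r}}\qquad\text{for all }S\subset\Omega\text{ with }|S|\leq k(r).
\end{equation}
Then $\Omega$ has an invariant partition into at most $\Lambda$ blocks, and the stabilizer of each block induces the alternating or symmetric group on it.
\end{corollary}

\begin{proof}
Let $B$ be a minimal block with more than one element, possibly $\Omega$ itself, and put $b=|B|$. Then $G_B$ is primitive on $B$. The orbit of an ordered pair of distinct members of $B$ has size at most $db$. So \eqref{hyp2} gives $b\geq d/\Lambda\geq d^{9/10}$, and $[G:G_B]\leq\Lambda$. For $S\subset B$ with $|S|\leq k(r)$, the pointwise stabilizer of $S$ in $G_B$ has index at least $\Lambda^{-2}b^{\dim\langle S\rangle/r}$. Since $\Lambda^2\leq b^{2/9}\leq b^{1/4}$, Proposition \ref{primitive} applies to $G_B$.
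\end{proof}

\section{Proof of Theorem \ref{arith}}\label{lehmersec}

\begin{proof}[Proof of Theorem \ref{arith}]
Let $\Omega$ be the Galois orbit of the line $\Q\alpha\subset\V$, so that $|\Omega|=d$. Let $G$ be the image of $\Gal(\Qb/\Q)$ in $\GL(\langle\Omega\rangle)$. Let $K'$ be the fixed field of the stabilizer of the line, and $K''$ that of the stabilizer of the vector $\alpha\in\V$. An automorphism that preserves the line acts on it by $\pm1$, because it preserves heights. Thus $[K':\Q]=d$ and $[K'':K']\leq2$. Clearly $K'\subset\Q(\alpha+\alpha^{-1})$ and $K''\subset\Q(\alpha)$.

Let $\gamma\in K''$ be the norm of $\alpha$ from $\Q(\alpha)$ to $K''$. In $\V$ we have $\gamma=[\Q(\alpha):K'']\,\alpha$, and so
\begin{equation}\label{gamma}
0<h(\gamma)=\frac{\mu(\alpha)}{[K'':\Q]}\leq\frac{\mu(\alpha)}{d}.
\end{equation}

Let $S\subset\Omega$ be nonempty with $|S|\leq k(1)$, and put $e=\dim\langle S\rangle$. Choose conjugates $\gamma_1,\dots,\gamma_e$ of $\gamma$ on $e$ independent lines of $S$. They generate a field of degree $D\leq2^e[G:G_{(S)}]$, and also $D\leq(2d)^e$. Theorem \ref{delsinne} and \eqref{gamma} give
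\[
2^e[G:G_{(S)}]\geq D\geq\frac{c_e\,d^{\,e}}{\mu(\alpha)^e\,\big(\log(3(2d)^e)\big)^{\kappa_e}}.
\]
This is \eqref{hyp2} with $r=1$, once $\kappa$ is a large enough absolute constant. Enlarging $\kappa$, we also have $d\geq\Lambda^{10}\geq b_0(1)^2$.

Corollary \ref{transitive} now provides a block $B$ containing $\Q\alpha$, of size $m\geq d/\Lambda$. Take $K$ to be the fixed field of its stabilizer.

Finally, let $G_0$ be the kernel of the action of $G$ on the set of blocks. There are fewer than $m$ blocks, so $G/G_0$ has no section $\Alt_m$. Hence $G_0^B$ is a nontrivial normal subgroup of $G_B^B$, and it contains $\Alt_m$. So $\Alt_m$ is a composition factor of $G$, which is a quotient of the Galois group of $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lehmer}]
By Theorem \ref{arith} we have $d<\Lambda^{10}$, that is,
\[
2+\mu(\alpha)>d^{1/(10\kappa)}/\log3d.
\]
This proves the corollary when $d$ exceeds an absolute constant. For the remaining $d$, the number $\gamma$ has bounded degree. Its height is then bounded below by Northcott's theorem, and \eqref{gamma} finishes the proof.
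\end{proof}

\section{Proof of Theorems \ref{main} and \ref{onecusp}}\label{fillings}

\subsection{Preparations}
Let $N_i$ be a sequence of fillings of an $n$-cusped manifold $\M$, on a fixed nonempty set of cusps and along slopes that tend to infinity. Let $z$, $s_j$, $t_j$ be the data of Section \ref{hol}, and put $R=\max_j|s_j|$. All of these depend on $i$, and $\sys N_i$ is comparable to $R^{-2}$.

\begin{convention}
We fix a nonprincipal ultrafilter on the indices. Assertions are made for almost all $i$, and limits are taken along the ultrafilter. We write $x\lesssim y$ if $x\leq R^{o(1)}y$, and $x\approx y$ if $x\lesssim y\lesssim x$. We call $x$ \emph{negligible} if $x\lesssim1$. An assertion proved for every sequence of choices holds uniformly in the choice, as one sees by making the worst choice for each $i$.
\end{convention}

The first lemma is Jeon's bounded height theorem \cite{J0}. We include a short proof, by the method of Habegger \cite{Ha}.

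\begin{lemma}\label{height}
We have $h(z)=O(1)$, and hence $h(t_j)=O(1/|s_j|)$ for every $j$.
\end{lemma}

\begin{proof}
The polynomials over $\Qb$ that vanish at $z$ for almost all $i$ form a prime ideal. Let $Y\subset\widetilde\X$ be its zero set. Then $z\in Y$, and $z$ avoids any given proper closed subset of $Y$ defined over $\Qb$. We may assume $e=\dim Y\geq1$.

Put $\phi_j=\lim s_j/|s_j|\in\mathbb{R}^2$. By (T), after renumbering, the functions $\phi_j\cdot(u_j,v_j)$ with $j\leq e$ are local coordinates near some smooth point of $Y$ in $\Xan$. For a large integer $T$, choose $(a_j,b_j)\in\Z^2$ within distance $1$ of $T\phi_j$, and let
\[
\Psi=(M_j^{a_j}L_j^{b_j})_{j\leq e}:Y\longrightarrow\Gm^e.
\]
As $T\to\infty$, the map $T^{-1}\log\Psi$ converges to these local coordinates. So its image contains a fixed ball, and all points of a nonempty open subset of $\Gm^e$ have at least $cT^e$ preimages. Thus $\deg\Psi\geq cT^e$. Here and below $c,c',C,C'$ are positive and independent of $T$ and $i$.

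On the closure of the graph of $\Psi$, let $H$ and $D$ be the hyperplane classes pulled back from $\mathbb{P}^{2n+a}$ and $\mathbb{P}^e$. Both are nef, and $D^e\geq cT^e$. Also $D^{e-1}\cdot H\leq CT^{e-1}$, since $\Psi$ is given by forms of degree $O(T)$. By Siu's criterion \cite[Theorem 2.2.15]{La}, a difference $D-D'$ of nef classes is big if $D^e>eD^{e-1}\cdot D'$. So $D-c'TH$ is big for a suitable rational $c'$. The associated height is bounded below outside a proper closed subset, whence
\[
h(\Psi(z))\geq c'T\,h(z)-O_T(1).
\]
On the other hand, by \eqref{core} the $j$th coordinate of $\Psi(z)$ is $t_j^{\,p_jb_j-q_ja_j}$, and $|p_jb_j-q_ja_j|\leq2|s_j|$ for almost all $i$. Moreover $|s_j|\,h(t_j)\leq h(M_j)+h(L_j)$. Hence $h(\Psi(z))\leq C'h(z)$. Taking $T>2C'/c'$ proves the lemma.
\end{proof}

Let $J$ be the set of $j$ for which $|s_j|$ is not negligible. Let $W\subset\V$ be the group generated by the $t_j$ with $j\in J$; it is nonzero. Let $\pi:\widetilde\X\to\Gm^{2|J|}$ be the projection to the coordinates $M_j,L_j$ with $j\in J$. Since the slopes are primitive, the coordinates of $\pi(z)$ also generate $W$, and $F_W=\Qab(\pi(z))$.

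B\'ezout's theorem, applied to the filling equations, gives $\deg W=O(R^n)$. Every group $A$ considered below lies in a sum of boundedly many conjugates of $W$. So $\deg A\leq R^{O(1)}$, and Lemma \ref{lattice}(1) gives
\begin{equation}\label{lower}
\deg A\cdot\covol A\gtrsim1.
\end{equation}

\begin{definition}
Such a group $A$ is \emph{tight} if $\deg A\cdot\covol A\approx1$.
\end{definition}

The zero group is tight, and so are the conjugates of a tight group. Suppose $A$ and $A'$ are tight. Multiply parts (2) and (3) of Lemma \ref{lattice} and compare with \eqref{lower}. We find that $A+A'$ and $A\cap A'$ are tight, and that
\begin{equation}\label{modular}
\deg(A+A')\deg(A\cap A')\approx\deg A\deg A'.
\end{equation}

\begin{lemma}\label{tight}
The group $W$ is tight.
\end{lemma}

\begin{proof}
Let $\mathcal{L}$ be the kernel of the map $\Z^{2|J|}\to W$ given by $\lambda\mapsto\pi(z)^\lambda$. It is a primitive sublattice. So $W\cong\Z^{2|J|}/\mathcal{L}$ has determinant $1/\det\mathcal{L}$ for the quotient Euclidean norm. By Lemma \ref{height}, $h$ is at most a constant times this norm. Hence $\covol W=O(1/\det\mathcal{L})$.

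Choose a reduced basis $\{\lambda_l\}$ of $\mathcal{L}$, so that $\prod|\lambda_l|=O(\det\mathcal{L})$. Each $\zeta_l=\pi(z)^{\lambda_l}$ is a root of unity. Consider on $\widetilde\X$ the equations
\[
\pi^{\lambda_l}=\zeta_l\ \text{ for all }l,\qquad M_j^{p_j}L_j^{q_j}=1\ \text{ for }j\notin J.
\]
They are defined over $\Qab$ and hold at $z$. They imply the filling equations for $j\in J$, since the exponents of these lie in $\mathcal{L}$. So $z$ is an isolated solution, and so are its conjugates over $\Qab$. By B\'ezout's theorem,
\[
\deg W=O\Big(\det\mathcal{L}\cdot\prod_{j\notin J}|s_j|\Big)\lesssim\det\mathcal{L}.\qedhere
\]
\end{proof}

\subsection{Conjugates with the same span}
The next lemma is the step at which coincidences are turned into automorphisms.

\begin{lemma}\label{kummer}
The group $\Gal(\Qb/F_W)$ has negligible index in the stabilizer of the subspace $\Q W$ in $\Gal(\Qb/\Qab)$.
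\end{lemma}

\begin{proof}
The stabilizer acts on $\Q W$ through a finite group of rational matrices, whose order is bounded by (G1). If $g$ is in the kernel of this action, then $g\pi(z)=\zeta_g\pi(z)$ for a torsion point $\zeta_g$. Since $g$ fixes all roots of unity, $g\mapsto\zeta_g$ is a homomorphism, and its kernel is $\Gal(\Qb/F_W)$. We must show that its image $\Theta\subset\Gm^{2|J|}$ has negligible order.

Among the sequences of $\Q$-irreducible subvarieties $Z\subset\widetilde\X$ that contain $z$ and have negligible degree, choose one of least dimension. By minimality and B\'ezout's theorem,
\begin{equation}\label{generic}
\text{a polynomial over $\Q$ of negligible degree that vanishes at $z$ vanishes on $Z$.}
\end{equation}
In particular, the filling equations with $j\notin J$ hold on $Z$.

Let $\Delta=\deg Z$, and let $Z'$ be the Zariski closure of $\pi(Z)$. It is the zero set of polynomials over $\Q$ of degree at most $\Delta$. Each such polynomial $f$ vanishes on $\Theta\pi(z)$, because these points are conjugates of $\pi(z)$. Group the monomials of $f$ according to the character of $\Theta$ that they define. By the independence of characters, each partial sum vanishes at $\pi(z)$. By \eqref{generic}, it vanishes on $Z'$.

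Let $H$ be the common kernel of the characters that are trivial on $\Theta$ and have all exponents at most $\Delta$ in absolute value. Then $\Theta\subset H$. Translation by an element of $H$ multiplies each partial sum by a constant, so it is an automorphism of $Z'$. If $H$ is finite, Hadamard's inequality gives $|\Theta|\leq|H|\leq(2n\Delta)^{2n}$, and we are done.

Otherwise the Lie algebra of $H$ contains a nonzero real vector $\xi$, in logarithmic coordinates, and $\xi$ is tangent to $Z'$ at every smooth point. At a general point of $Z\cap\Xan$, generic smoothness lifts $\xi$ to a tangent vector of $Z$. For $j\in J$, the $j$th component of this vector is real, so it is killed by some form $a_j\,du_j+b_j\,dv_j$ with $(a_j,b_j)$ real and nonzero. For $j\notin J$, it is killed by $p_j\,du_j+q_j\,dv_j$. This contradicts (T).
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
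Suppose the theorem fails. Then there are pairwise non-isometric $N_i$ of volume at most $V$ such that $\Gal(N_i)$ has no section $\Alt_m$ with $m\geq(\sys N_i)^{-1/i}$. After passing to a subsequence, we are in the situation above. It suffices to find $\theta>0$ such that, for almost all $i$, the group $\Gal(N_i)$ has a section $\Alt_m$ with $m\geq R^{\theta}$.

Among the tight subgroups of $W$ of smaller rank than $W$, choose one, $U$, of largest rank. By Lemma \ref{lattice}(4) we may assume that $W/U$ is torsion free. Then
\begin{equation}\label{dichotomy}
\text{a tight group between $U$ and $W$ equals $U$ or has finite index in $W$.}
\end{equation}
Put $r=\rk W/U\geq1$ and $\delta=\deg W/\deg U$. By tightness, $\delta\approx\covol U/\covol W$. Apply Lemma \ref{lattice}(5) to $r$ of the generators $t_j$, and use Lemma \ref{height}. This gives $\delta\gtrsim\min_{j\in J}|s_j|$. By the definition of $J$, there is a constant $\theta>0$ with
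\[
\delta\geq R^{2\theta}.
\]

Let $\Gamma=\Gal(\Qb/F_U)$. It acts on $\V/\Q U$. Let $\Omega$ be the orbit of the $r$-dimensional subspace $\Q W/\Q U$, and put $d=|\Omega|$. By Lemma \ref{kummer}, $d\approx\delta$. For $g\in\Gamma$, the group $gW\cap W$ is tight and contains $U$. By \eqref{dichotomy}, distinct members of $\Omega$ therefore meet in $0$.

Let $S\subset\Omega$ consist of the images of $g_1W,\dots,g_kW$, where $k\leq k(r)$. Put $A_0=U$ and $A_l=g_1W+\dots+g_lW$. All these groups are tight. Apply \eqref{dichotomy} to $g_l^{-1}A_{l-1}\cap W$. There are two cases.
\begin{enumerate}
\item The intersection is $U$. Then $\rk A_l=\rk A_{l-1}+r$, and $\deg A_l\approx\delta\deg A_{l-1}$ by \eqref{modular}.
\item The intersection has finite index in $W$. Then $\rk A_l=\rk A_{l-1}$, and $\deg A_l\geq\deg A_{l-1}$.
\end{enumerate}
The first case occurs $\dim\langle S\rangle/r$ times, so
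\[
[F_{A_k}:F_U]\gtrsim d^{\frac{\dim\langle S\rangle}{r}}.
\]
By Lemma \ref{kummer}, applied to each $g_lW$, the group $\Gal(\Qb/F_{A_k})$ has negligible index in $\Gamma_{(S)}$. So the finite image of $\Gamma$ in $\GL(\langle\Omega\rangle)$ satisfies \eqref{hyp2} with a negligible $\Lambda$. By Corollary \ref{transitive}, it has a section $\Alt_m$ with $m\geq d/\Lambda\geq R^\theta$.

Thus $\Alt_m$ is a section of the Galois group of the normal closure of $\Q(t_1,\dots,t_n)$. Since $t_j+t_j^{-1}\in k(N_i)$, that group has a normal $2$-subgroup whose quotient is a quotient of $\Gal(N_i)$. So $\Alt_m$ is a section of $\Gal(N_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onecusp}]
Write $t=t_s$ for the number in \eqref{core} and $P_s=(t^{-q},t^p)\in\X$. Constants depend on $\M$. Lemma \ref{height} holds for every sequence of slopes that tends to infinity, so $h(t)\leq C/|s|$ for all long $s$. Together with \eqref{upper} and Theorem \ref{delsinne}, this gives
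\[
\frac{c\,|s|}{(\log|s|)^{\kappa_1}}\leq[\Q(t):\Q]\leq C|s|,\qquad\mu(t)\leq C.
\]
No component of $\X$ is a translate of a subtorus, because the cusp shape is irrational. The conjugates of $t$ that lie on the line $\Q t\subset\V$ give distinct conjugates of $P_s$ in one group of rank $2$. By Lemma \ref{ess} their number is bounded. So
\begin{equation}\label{bottom}
[\Q(t):\Q]\leq C\,d(t).
\end{equation}
Hence Theorem \ref{arith} applies to $t$ when $|s|$ is large, with $\Lambda=O((\log|s|)^\kappa)$. It gives $K\subset K'\subset\Q(t+t^{-1})\subset k(\M_s)$. The bounds on the degrees follow from the estimates above and \eqref{upper}, with $\kappa_0=\kappa+\kappa_1+1$.
\end{proof}

\section{Proof of Theorem \ref{bloch}}\label{relations}

In this section $\M$ has one cusp, of shape $\tau$. For a long slope $s$, let $w_s\in\Xan$ be its filling point, written as a column vector. Let $x_s=\Q t_s\subset\V$, and let $\overline{x}_s$ be the complex conjugate line.

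\subsection{Automorphisms}
The first lemma is known \cite{J1,JO}. We recall the proof, which is the one-cusped case of the argument with the primary matrix in \cite{J2}.

\begin{lemma}\label{aut}
The elements of $\Aut^\pm\X$ that preserve $\Xan$ have determinant $1$, and they form a cyclic group of order $2$, $4$ or $6$. Every other element has eigenvalues $1$ and $-1$.
\end{lemma}

\begin{proof}
The germ $\Xan$ is not a line, since $\X$ is an algebraic curve and $\tau$ is irrational. So $v-\tau u=c\,u^k+\cdots$ on $\Xan$, with $c\neq0$ and $k\geq3$.

Let $\sigma$ preserve the germ. It multiplies the tangent vector $(1,\tau)^T$ by some $\omega$, which determines $\sigma$. It multiplies the linear form $v-\tau u$ by the other eigenvalue $\overline\omega$. Comparing terms of degree $k$ gives $\omega^k=\overline\omega$. So $\omega$ is a root of unity of degree at most $2$, and $\det\sigma=1$. The first assertion follows, since $-I$ belongs to the group.

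Any other element reverses the sign of $\mathrm{Im}\,\tau$, so it has negative determinant. It also has finite order, so its eigenvalues are $1$ and $-1$.
\end{proof}

The second lemma is a version of Jeon's rigidity of core holonomies \cite{J1}.

\begin{lemma}\label{related}
Let $|s|$ and $|s'|$ be sufficiently large. If $x_s=x_{s'}$ (resp.\ $x_s=\overline x_{s'}$), then $s$ and $s'$ are related by an element of $\Aut^\pm\X$ of determinant $1$ (resp.\ $-1$). Moreover $x_s\neq\overline x_s$.
\end{lemma}

\begin{proof}
Consider a sequence of counterexamples to the first assertion, with both slopes tending to infinity. Let $\X_0$ be the component of $\X$ over $\Qb$ that contains $\exp\Xan$. The surface $\X_0\times\X_0$ lies in no proper algebraic subgroup, and each point $(P_s,P_{s'})$ lies in an algebraic subgroup of dimension $1$. By Theorem \ref{bmz}, a subsequence lies in one algebraic subgroup $H$ of dimension at most $2$.

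Since $(w_s,w_{s'})\to0$, these vectors eventually lie in the Lie algebra of $H$, which is defined over $\Q$. The two coordinates of $w_s$ are linearly independent over $\mathbb{R}$, and so are those of $w_{s'}$. Hence the Lie algebra projects onto both factors, and it is the graph of some $\sigma\in\GL_2(\Q)$.

The curves $\sigma\Xan$ and $\Xan$ share a sequence of nonzero points converging to $0$, so their germs agree. From $s'\sigma w_s=2\pi\sqrt{-1}=s\,w_s$ we get $s'\sigma=s$. This is a contradiction.

The case $x_s=\overline x_{s'}$ is the same, with $\X_0\times\overline{\X_0}$ and $(w_s,\overline{w_{s'}})$, and it gives $s'\sigma=-s$. If $x_s=\overline x_s$, then $s$ is an eigenvector of an element of determinant $-1$. By Lemma \ref{aut}, there are only finitely many such slopes.
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{bloch}(1)]
Let $Y$ be the Zariski closure of the graph of $\sigma$ on $\Xan$. We take it in $\mathcal{D}\times\mathcal{D}$ if $\det\sigma=1$, and in $\mathcal{D}\times\overline{\mathcal{D}}$ if $\det\sigma=-1$. It is an irreducible curve over $\Qb$. Using primes for the second factor, we have $M'\wedge L'=(\det\sigma)\,M\wedge L$ on $Y$, up to torsion. By \eqref{wedge},
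\[
\xi=\sum_l[z_l]-(\det\sigma)\sum_l[z_l']
\]
lies in the rational Bloch group of $\Qb(Y)$. So its Bloch--Wigner function has zero differential and is constant on $Y$. The same holds on each Galois conjugate of $Y$.

By Borel's theorem (see \cite{NY}), an element of $\mathcal{B}(\Qb)\otimes\Q$ is determined by the Bloch--Wigner values of its conjugates. Hence $\xi$ has the same value at all algebraic points of $Y$. Comparing the points given by $(0,0)$ and $(w_s,\sigma w_s)$ yields the two formulas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bloch}(2)]
By Lemma \ref{related}, the lines $x_s$ and $\overline x_s$ of pairwise unrelated long slopes are all distinct. For such a line $x$, let $\beta_x$ be the corresponding element $\beta(\M_s)$ or $\overline{\beta(\M_s)}$. Suppose that
\begin{equation}\label{rel}
\sum_{x\in I}c_x\beta_x\in\Q\beta(\M)+\Q\overline{\beta(\M)},
\end{equation}
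where $I$ is finite and nonempty and all $c_x\neq0$. Choose $x_0\in I$ whose slope has the largest norm $R$, and put $\ell=(\log R)^{\kappa_0}$. We take $R_0$, and hence $R$, large in terms of $\M$ alone. We shall find Galois automorphisms that move $x_0$ and fix every other term of \eqref{rel}.

Let $G$ be the Galois group of a finite normal extension of $\Q$ over which all the data are defined. The proofs of Theorems \ref{arith} and \ref{onecusp} partition each $G$-orbit that meets $I$ into at most $\ell$ blocks. The stabilizer of each block induces on it an alternating or symmetric group of degree at least $7$. Fix one such partition for each orbit. The block $B$ containing $x_0$ has size $m\geq R/\ell$. By Lemma \ref{stab} and Theorem \ref{onecusp},
\begin{equation}\label{index}
\text{the stabilizer of $\beta_x$ is a subgroup of $G_x$ of index at most $\ell$.}
\end{equation}

Let $G_0$ be the normal subgroup of $G$ that preserves every block. The quotient $G/G_0$ embeds in a product of symmetric groups of degree at most $\ell<m$, so it has no section $\Alt_m$. Hence $G_0^B\supset\Alt_m$.

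\begin{claim}\label{unlinked}
For each block $B'\neq B$, the pointwise stabilizer of $B'$ in $G_0$ induces a group containing $\Alt_m$ on $B$.
\end{claim}

\begin{proof}[Proof of Claim \ref{unlinked}]
This stabilizer is normal in $G_0$, so otherwise it acts trivially on $B$. Then $G_0^B$ is a quotient of $G_0^{B'}$, which is trivial, alternating or symmetric. It follows that $|B'|=m$ and that the quotient map is an isomorphism. As $m>6$, there is a unique $y\in B'$ with the same stabilizer in $G_0$ as $x_0$. By uniqueness, $G_{x_0}\cap G_{B'}$ fixes $y$. So the $G$-orbit of the pair $(x_0,y)$ has size at most $CR\ell$.

The lines $x_0$ and $y$ are distinct, since they lie in distinct blocks. They are spanned by conjugates $t$ and $t'$ of core holonomies. Both slopes have norm at least $m/C$ by \eqref{upper}, so $h(t)h(t')\leq C\ell^2/R^2$. By \eqref{bottom}, $[\Q(t,t'):\Q]\leq CR\ell$. For large $R$ this contradicts Theorem \ref{delsinne}.
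\end{proof}

If two normal subgroups of $G_0$ induce groups containing $\Alt_m$ on $B$, then so does their commutator subgroup, and hence their intersection. So the subgroup $G_1\subset G_0$ that fixes all blocks other than $B$ pointwise induces a group containing $\Alt_m$ on $B$.

The set $I\cap B$ has bounded size. Indeed, if $x_s$ or $\overline x_s$ is conjugate to $x_0$, then some conjugate of $P_s$ has both coordinates in $x_0$. Different slopes give different points of $\X$ in this way, and Lemma \ref{ess} bounds their number. Let $B_0=(B\setminus I)\cup\{x_0\}$. Then $|B_0|\geq m-C>\ell$.

Choose a subgroup $T\subset G_1$ which fixes $B\setminus B_0$ pointwise, induces the alternating group on $B_0$, and is minimal with these properties. Every action of $T$ on a set with at most $\ell$ elements is trivial. Indeed, the kernel of such an action still induces the alternating group on $B_0$, so it equals $T$.

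For $x\in I\setminus\{x_0\}$, the group $T$ fixes $x$. By \eqref{index}, the $T$-orbit of $\beta_x$ has at most $\ell$ elements, so $T$ fixes $\beta_x$. It also fixes $\beta(\M)$ and $\overline{\beta(\M)}$, whose Galois orbits have bounded size. By \eqref{rel}, $T$ fixes $\beta_{x_0}$. By \eqref{index}, it then fixes $x_0$. But $T$ is transitive on $B_0$, a contradiction.
\end{proof}

\end{document}
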